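# A dimension-free maximal inequality over all 1-symmetric convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete maximal operator formed with all 1-symmetric convex bodies simultaneously is bounded on $\ell^p(\mathbb Z^d)$ for every $p>1$, with a constant depending only on $p$. This contains the known maximal theorems for sampled Gaussians, Euclidean balls and cubes, and proves a conjecture of Niksiński in a stronger form. It also proves the continuous dimension-free conjecture for 1-symmetric bodies. We then extend the jump, variation and oscillation inequalities for sampled Gaussians to all sampled even log-concave profiles.

## 1. Introduction

A convex body in $\mathbb R^d$ is *1-symmetric* if it is invariant under permutations and sign changes of the coordinates. For a finite nonempty $S\subset\mathbb Z^d$, let $\mu_S$ be the uniform probability measure on $S$.

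### Previous results

Mirek, Szarek and Wróbel [1] proved dimension-free maximal, jump, variation and oscillation inequalities on $\ell^p(\mathbb Z^d)$, $1<p<\infty$, for the normalized Gaussians proportional to $e^{-\pi|y|^2/t}$. The best related dimension-free maximal inequalities are as follows.

* Jin and Su [2] and Hormozi, Niksiński and Wróbel [3] treated discrete Euclidean balls for all $p>1$, answering a question of Stein. The paper [3] also treats spheres for $p\ge2$ and $d\ge5$.
* Mirek, Szarek and Wróbel [4] treated discrete cubes for all $p>1$. The range $p>3/2$ is due to Bourgain, Mirek, Stein and Wróbel [5].
* For the dilates of one 1-symmetric body and $p\ge2$, Niksiński [6] treated dyadic radii and, separately, small radii. He conjectured the bound over all radii for $p\ge2$ [6, Conjecture 1.7]. See [7] for partial results on cross-polytopes.
* On $\mathbb R^d$, the bound for the dilates of a symmetric convex body is known for $p>3/2$ (Bourgain [8], Carbery [9]) and conjectured for $p>1$. The full range is known for $\ell^q$ balls (Stein [10], Müller [11], Bourgain [12]).

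### New results

For $y,z\in\mathbb Z^N$, write $z\prec y$ if
$$\sum_i(|z_i|-t)_+\le\sum_i(|y_i|-t)_+\qquad\text{for all }t\ge0 .$$
Let $\mathcal K_d$ be the set of probability measures $g$ on $\mathbb Z^d$ such that $g(z)\ge g(y)$ whenever $z\prec y$.

**Theorem 1.** *For $1<p\le\infty$ there is $C_p$ such that, for all $d$ and all $f\in\ell^p(\mathbb Z^d)$,*
$$\Big\|\sup_{g\in\mathcal K_d}|g*f|\Big\|_p\le C_p\|f\|_p .$$
*In particular, with the supremum over all 1-symmetric convex bodies $K\subset\mathbb R^d$,*
$$\Big\|\sup_K|\mu_{K\cap\mathbb Z^d}*f|\Big\|_p\le C_p\|f\|_p .$$

The supremum is inside the norm, so the shape of the body may vary from point to point, as well as its size.

**Corollary 2.** *With the same supremum and the same constant,*
$$\Big\|\sup_K\frac1{|K|}\int_K|f(\cdot-y)|\,dy\Big\|_{L^p(\mathbb R^d)}\le C_p\|f\|_{L^p(\mathbb R^d)}.$$

By a *log-concave law* we mean a probability measure $\nu=e^{-V}$ on $\mathbb Z$, where $V:\mathbb Z\to(-\infty,\infty]$ is even and convex. As in [1], $N_\lambda$ is the $\lambda$-jump counting function, $V^q$ is the $q$-variation, and $O^2_I$ is the 2-oscillation along a finite increasing sequence $I$. All three are taken in the variable $t$.

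**Theorem 3.** *Let $(\nu_t)_{t>0}$ be log-concave laws such that $\nu_t(y)/\nu_t(0)$ is nondecreasing in $t$ for each $y$. Put $G_tf=\nu_t^{\otimes d}*f$. For $1<p<\infty$ and $q>2$,*
$$\sup_{\lambda>0}\|\lambda N_\lambda(G_tf)^{1/2}\|_p+\sup_I\|O_I^2(G_tf)\|_p\le C_p\|f\|_p,\qquad \|V^q(G_tf)\|_p\le C_{p,q}\|f\|_p .$$
*The constants depend neither on $d$ nor on the family $(\nu_t)$.*

This applies to $\nu_t(y)\propto e^{-V(y/t)}$ for every even convex $V:\mathbb R\to[0,\infty]$ with $V(0)=0$ and $V\not\equiv0$. For $V(x)=\pi x^2$, Theorems 1 and 3 give the whole of [1, Theorem 1.1].

Theorem 1 is limited in three ways. Permutation invariance cannot be dropped [5, Theorem 2]. There is no dimension-free weak $(1,1)$ bound, even for cubes [13, 14]. Jump and variation bounds fail for Euclidean balls, because the multiplier of $\{|y|^2\le n\}$ at $(\frac12,\dots,\frac12)$ tends to $(-1)^n$ as $d\to\infty$ (see [3]). We make no claim about spheres.

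### Method

We expand the map $\nu\mapsto\nu^{\otimes d}*f$ in polynomials of degree $n$ and size $\varrho^n$, with $\varrho<1$ independent of $d$. Such a polynomial can also be evaluated at $\mu_S$, and the value depends only on the $n$-dimensional marginal of $\mu_S$. At a given scale, all marginals are dominated by boundedly many product measures, with an arbitrarily small exponential loss. The gain $\varrho^n$ absorbs that loss.

Comparison with product kernels and their parity twists comes from [2, 3], and complex interpolation along segments of one-dimensional measures from [4]. The scale parameter is that of [6]. The domination is in the spirit of de Finetti reductions [19], and uses the optimality conditions for log-concave maximum likelihood [20]. The summation over scales follows [9, 18, 21].

Besides classical inequalities and complex interpolation, we use three known facts.

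* **(F1)** If $(H_t)$ is a continuous convolution semigroup of symmetric probability measures on $\mathbb Z^d$ and $1<p<\infty$, then $\sup_t|H_tf|$ and $(\sum_{k\in\mathbb Z}|H_{2^{k-1}}f-H_{2^k}f|^2)^{1/2}$ have $\ell^p$ norm at most $C_p\|f\|_p$ [15].
* **(F2)** The discrete heat semigroup satisfies the inequalities of Theorem 3 ([16, 17]; see [1, §7]).
* **(F3)** For continuous $F$ on $[0,1]$, one has $V^2(F)\le C\sum_{l\ge0}\big(\sum_{0\le m<2^l}|F((m+1)2^{-l})-F(m2^{-l})|^2\big)^{1/2}$ (see [18]).

**Notation.** Throughout, $R\in2^{\mathbb Z}$ and
$$a=\min(1,R),\qquad L=\max(1,R),\qquad\tau=aL^2 .$$
Constants $C,c>0$ never depend on $d$ or $R$. In Sections 2 and 3 they are absolute unless they carry a subscript. We write $\|\theta\|=\operatorname{dist}(\theta,\mathbb Z)$, $\mathbf h=(\frac12,\dots,\frac12)$, $\chi(y)=(-1)^{y_1+\dots+y_d}$, and $Jf=\chi f$. The marginal of $\mu$ on the first $N$ coordinates is $\mu^{(N)}$.

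## 2. Preliminaries

Call a finite nonempty $S\subset\mathbb Z^d$ a *Schur set* if $y\in S$ and $z\prec y$ imply $z\in S$. The nonempty level sets $\{g>t\}$, $t>0$, of any $g\in\mathcal K_d$ are Schur sets. Hence $g$ is an average of measures $\mu_S$, and it suffices to prove Theorem 1 for these.

If $K$ is 1-symmetric, then $K\cap\mathbb Z^d$ is a Schur set. Indeed, the sum of the $k$ largest $|y_i|$ equals $\min_{t\ge0}(kt+\sum_i(|y_i|-t)_+)$. So if $z\prec y$, Abel summation shows that any linear functional at $z$ is at most its maximum over the signed permutations of $y$. Thus $z$ lies in their convex hull.

Also, $\nu^{\otimes d}\in\mathcal K_d$ for every log-concave law $\nu=e^{-V}$, since $V-V(0)$ is an increasing limit of nonnegative combinations of the functions $(|\cdot|-t)_+$.

The *width* of a log-concave law is $s=1/\nu(0)-1$. For example,
$$\gamma_s(y)=(1+s)^{-1}(1+2/s)^{-|y|}$$
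is a log-concave law of width $s$.

**Lemma 4.** *Let $\nu$ be a log-concave law of width $s>0$, and let $u=\nu/\nu(0)$. Then*
$$u(y)\le C\min(1,s)e^{-c|y|/(1+s)}\quad(y\ne0),\qquad u(y)\ge c\min(1,s)\quad(|y|\le\lceil s/4\rceil).$$
*Moreover, $cs\le\int|y|\,d\nu\le Cs$, $\ \int(\log u)^2d\nu\le C$, and $|\hat\nu(\theta)|\le\nu(0)/(2\|\theta\|)$.*

*Proof.* On the positive integers, $u$ is nonincreasing, has sum $s/2$, and satisfies $u(y)\le u(k)^{y/k}$ for $y\ge k$. For $k=\lceil s\rceil$ we have $u(k)\le s/(2k)\le\min(1,s)/2$, which gives the upper bound. For $k=\lceil s/4\rceil$ we have $s/2\le k-1+k\sum_{i\ge1}u(k)^i$, which gives the lower bound. The moment bounds follow by summation, using $u(\log u)^2\le C\sqrt u$.

Finally, $\nu$ is a nonnegative combination of indicators of symmetric intervals, with coefficients summing to $\nu(0)$. Each indicator has Fourier transform at most $1/|\sin\pi\theta|$ in modulus. ∎

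## 3. Domination by product measures

Put $m(S)=\max_{y\in S}|y|_1$. Let $\mathcal S_R$ be the finite family of Schur sets with $Rd\le m(S)<2Rd$. Every Schur set other than $\{0\}$ belongs to exactly one $\mathcal S_R$. If $\mathcal S_R$ is nonempty, then $2Rd>1$.

**Lemma 5.** *Let $S\in\mathcal S_R$, $\mu=\mu_S$, $1\le N\le d$, $y\in\mathbb Z^N$ and $l=|y|_1$.*

(a) *$\mu^{(N)}(y)\le1/\#\{z:z\prec y\}$ and $\mu^{(N)}(y)\le(1+R/5)^{-N}$.*

(b) *If $R\le1/16$, then $\mu^{(N)}(y)\le(1+R/5)^{-N/3}(8R)^l$.*

(c) *If $R\ge1/8$ and $N\le d/2$, then $\mu^{(N)}(y)\le4^N(1+R/5)^{-N}2^{-l/(16R)}$.*

*Proof.* (a) If $z\prec y$, then $(z,y')\prec(y,y')$ for every $y'$, so $\mu^{(N)}(z)\ge\mu^{(N)}(y)$. This gives the first bound. It also gives $\mu^{(N)}(y)\le\mu^{(N)}(0)=|S_{d-N}|/|S_d|$, where $S_k=\{x\in\mathbb Z^k:(x,0)\in S\}$. It remains to show that $|S_{k+1}|\ge(1+R/5)|S_k|$. For $k=0$ this holds because $|S_1|\ge2R+1$.

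Let $1\le k<d$, and let $\rho$ be the mean of $|x|_1/k$ over $S_k$. Given $x\in S_k$, $j\le k$ and $1\le v\le|x_j|$, reduce $|x_j|$ by $v$ and append the coordinate $v\operatorname{sgn}x_j$. The result is a point of $S_{k+1}$ with nonzero last coordinate. Together with $j$, it determines $x$ and $v$. Therefore $|S_{k+1}|\ge(1+\rho)|S_k|$.

Put $\beta=\log(1+2/R)$. Since $\sum_{v\in\mathbb Z}e^{-\beta|v|}=1+R$, Jensen's inequality gives
$$\beta\rho\ge k^{-1}\log|S_k|-\log(1+R).$$
If $R\ge1$, every point of $[-R,R]^d\cap\mathbb Z^d$ is $\prec$ any point with $\ell^1$ norm $m(S)$. Thus $|S_k|\ge(2R+1)^k$ and $\rho\ge\frac R2\log\frac32\ge R/5$.

If $R\le1/2$, note that $S$ contains every $\{0,\pm1\}$-vector with at most $m(S)$ nonzero entries. Split the $k$ coordinates into $\lceil kR\rceil\le m(S)$ blocks of sizes $b_i\le1/R$, and allow at most one nonzero entry per block. By Bernoulli's inequality, $|S_k|\ge\prod_i(1+2b_i)\ge e^{\beta Rk}$. Hence $\rho\ge R-R/\log5\ge R/5$.

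(b), (c) Suppose that $N\le d/2$, $y_1\ge\lfloor8R\rfloor$, and $h\ge1$ is an integer. We claim that
$$\mu^{(N)}(y+he_1)\le\frac{8R}h\,\mu^{(N)}(y).\tag{1}$$
If $(y+he_1,y')\in S$, at least $d/4$ coordinates of $y'$ have modulus at most $\lfloor 8R\rfloor$. Choose one and increase its modulus by $h$, keeping its sign and treating $0$ as positive. Decrease the first coordinate by $h$. By convexity the new point is $\prec$ the old one, so it lies in $S$. It has at most $2Rd/h$ coordinates of modulus at least $h$, so it arises in at most $2Rd/h$ ways. This proves (1).

Iterate (1) in each coordinate and then use (a). The choice $h=16R$ gives (c), and $h=1$ gives (b) when $N\le d/2$. In the remaining case of (b), we have $d>8$ and may assume $l<d/8$. Pass to the marginal on $\lfloor d/2\rfloor\ge N/3$ coordinates containing the support of $y$. ∎

Let $\mathcal L_R$ be the set of log-concave laws with width in $[R/A,AR]$, where $A\ge2$ is a large absolute constant. It is essential that $A$ does not depend on $\varepsilon$ in the next statement.

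**Proposition 6.** *For $\varepsilon>0$, $S\in\mathcal S_R$, $1\le N\le d$ and $y\in\mathbb Z^N$,*
$$\mu_S^{(N)}(y)\le C_\varepsilon e^{\varepsilon aN}\sup_{\nu\in\mathcal L_R}\nu^{\otimes N}(y).$$

*Proof.* Write $\mu=\mu_S$ and $l=|y|_1$. We may assume $\mu^{(N)}(y)>0$, so that $l<2Rd$.

*Step 1: atypical $l$.* Lemma 5(b) for $R\le1/16$, and Lemma 5(a) otherwise, give
$$\mu^{(N)}(y)\le e^{-caN+Cl/L}\,\gamma_{R/40}^{\otimes N}(y).$$
If $l\ge4RN$, then $N\le d/2$, and Lemma 5(b), (c) give
$$\mu^{(N)}(y)\le e^{CaN-cl/L}\,\gamma_{100R}^{\otimes N}(y).$$
Here we used $8R(1+\frac1{50R})\le0.66$ for $R\le\frac1{16}$, and $\frac{\log2}{16}>\frac1{50}$. Since $aL=R$, we may now assume $c_1RN\le l\le C_1RN$, with absolute constants $c_1,C_1$.

*Step 2: $R\le R_0$, where $R_0=R_0(\varepsilon)<1$ is small.* Put $s=l/N\le1/2$. Every $\{0,\pm1\}$-vector with $l$ nonzero entries is $\prec y$. Lemma 5(a) and $l!\le e\sqrt l\,(l/e)^l$ give
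$$\mu^{(N)}(y)\le2^{-l}\binom Nl^{-1}\le e\sqrt l\,\Big(\frac{s}{2e(1-s)}\Big)^l\le e\sqrt l\,e^{3sl}\,\gamma_s^{\otimes N}(y).$$
As $l\le C_1aN$ and $s\le C_1R_0$, this suffices once $3C_1^2R_0\le\varepsilon/2$.

*Step 3: $R>R_0$.* Now $a\ge R_0$. It therefore suffices to obtain the factor $C_\eta e^{C\eta N}$ for every $\eta\in(0,1/4)$. If $N<1/\eta$, Lemma 5(a) gives $\mu^{(N)}(y)\le C^N\gamma_R^{\otimes N}(y)$, which is enough. Assume $N\ge1/\eta$.

Let $M=|y|_\infty$. Choose $\nu=e^{-V}$ maximizing $\nu^{\otimes N}(y)$ over the compact set of log-concave laws supported in $[-M,M]$. Then $V$ is finite on $[-M,M]$. Let $Z$ have law $\nu$. If $V+x\phi$ is even and convex on $[-M,M]$ for small $x>0$, normalizing and differentiating at $x=0$ gives
$$\mathbb E\phi(Z)\le\frac1N\sum_i\phi(y_i).\tag{2}$$
Taking $\phi=\pm V$ shows that $\nu^{\otimes N}(y)=e^{-N\mathcal H}$, where $\mathcal H=\mathbb EV(Z)$.

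Let $s$ be the width of $\nu$. Taking $\phi=|\cdot|$ and using Lemma 4 gives $s\le Cl/N$. Let $k\le s/2$ be the largest integer with $V(k)=V(0)$. The function $\phi=-(|\cdot|-k)_+$ is also admissible: either $k=M$, or $V$ has positive second difference at $\pm k$. Hence $l/N\le k+\mathbb E|Z|\le Cs$. Thus $\nu\in\mathcal L_R$.

We now count points $z\prec y$. Take $N'=\lfloor(1-2\eta)N\rfloor$ independent copies $Z_i$ of $Z$. The ratios
$$\frac{\#\{i:|Z_i|>t\}}{N'\,\mathbb P(|Z|>t)},\qquad t=0,1,\dots,M-1,$$
form a nonnegative martingale of mean one. By Doob's inequality, with probability at least $\eta$ they are all at most $(1-\eta)/(1-2\eta)$. On that event, integration in $t$ gives
$$\sum_{i\le N'}(|Z_i|-t)_+\le(1-\eta)N\,\mathbb E(|Z|-t)_+\qquad(t\ge0).\tag{3}$$
By Lemma 4, $V(Z)$ has bounded variance. By Chebyshev's inequality, $\sum_iV(Z_i)\ge N'\mathcal H-C\sqrt{N/\eta}$ with probability at least $1-\eta/2$. So at least $\frac\eta2\exp(N'\mathcal H-C\sqrt{N/\eta})$ points of $\mathbb Z^{N'}$ satisfy (3).

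Complete such a point by $N-N'\le3\eta N$ arbitrary integers in $[-b,b]$, where $b=\lfloor\mathbb E|Z|/3\rfloor$. Jensen's inequality gives $3(b-t)_+\le\mathbb E(|Z|-t)_+$. By (2) and (3), the completed point is $\prec y$. Lemma 4 gives $2b+1\ge c(1+s)\ge c'e^{\mathcal H}$. Consequently
$$\#\{z:z\prec y\}\ge\tfrac\eta2\exp\big(N\mathcal H-C\eta N-C\sqrt{N/\eta}\big),$$
and Lemma 5(a) finishes the proof. ∎

Put
$$\Omega(y)=\frac{Ba}Le^{-|y|/(BL)},\qquad\kappa(\theta)=a\min(1,L^2\|\theta\|^2).$$
For a large absolute $B$, every $\nu\in\mathcal L_R$ satisfies $\nu\le\Omega$ off the origin and $1-|\hat\nu|\ge\kappa/B$. The first bound is in Lemma 4. For the second, Lemma 4 shows that $\nu$ dominates $ca$ times the uniform law on $[-k,k]$, for some integer $k\ge\max(1,cL)$. The transform of that law has modulus at most $1-c\min(1,k^2\|\theta\|^2)$.

Let $\mathcal C_R\supset\mathcal L_R$ be the convex set of even probability measures $\nu$ on $\mathbb Z$ with
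$$\nu(y)\le\Omega(y)\quad(y\ne0),\qquad1-|\hat\nu|\ge\kappa/(2B).\tag{4}$$
Let $\mathcal M_R=\{\mu_S,\ \chi\mu_S:S\in\mathcal S_R\}$.

**Proposition 7.** *Let $\varepsilon>0$, $1\le p\le2$ and $1\le N\le d$. For every bounded $F:\mathbb Z^N\to\ell^p(\mathbb Z^d)$,*
$$\Big\|\max_{\mu\in\mathcal M_R}\Big|\int F\,d\mu^{(N)}\Big|\Big\|_p\le C_\varepsilon e^{\varepsilon aN}\sup_{\nu\in\mathcal C_R}\|F\|_{L^p(\nu^{\otimes N};\ell^p)} .$$

*Proof.* Assume $\varepsilon\le1$. Fix a large integer $\Theta$ and a small $\eta>0$. Split $\{1,\dots,\Theta L\}$ into consecutive blocks of length $\lceil\eta L\rceil$, the last possibly shorter. For $\nu\in\mathcal L_R$, define an even function $\bar\nu\ge\nu$ as follows.

1. On each block, replace $\nu$ by its value at the left endpoint.
2. Round these values, and $\nu(0)$, up to multiples of $\eta a/L$.
3. Take the minimum with $\Omega$ off the origin, and put $\bar\nu(y)=\Omega(y)$ for $|y|>\Theta L$.

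Since $\nu$ is monotone on the positive integers, the added mass is at most $Ca(\eta+\Theta\eta+e^{-\Theta/B})$. Choose $\Theta$ and then $\eta$ to make this at most $\varepsilon a$.

There are at most $C_\varepsilon$ possible functions $\bar\nu$. Indeed, there are at most $\Theta/\eta+1$ blocks, and each value of $\nu$, including $\nu(0)$, ranges over an interval of length at most $Ca/L$.

The normalization $\nu'=\bar\nu/\|\bar\nu\|_1$ satisfies $\nu\le(1+\varepsilon a)\nu'$. In particular $\nu'\ge\nu/2$, so $\nu'$ satisfies (4). By Proposition 6, every $\mu\in\mathcal M_R$ obeys
$$|\mu^{(N)}|\le C_\varepsilon e^{2\varepsilon aN}\sum_{\nu'}\nu'^{\otimes N}.$$
Now use $|\int F\,d\mu^{(N)}|^p\le\int|F|^p\,d|\mu^{(N)}|$ at each point of $\mathbb Z^d$, sum over the points, and rename $\varepsilon$. ∎

## 4. The estimate at one scale

Fix $p_0\in(1,2)$. Constants may now depend on $p_0$. Put
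$$\psi(\xi)=\sum_{j=1}^d\sin^2\pi\xi_j,\qquad\mathcal E(\xi)=\sum_{j=1}^d\kappa(\xi_j)\le\min(ad,\tau\psi(\xi)).$$

### A complex neighbourhood of contractions

Let $w(y)=1+y^2/\tau$. Let $X$ be the space of even complex measures on $\mathbb Z$ with finite norm $\|\sigma\|_X=\sum_y w(y)|\sigma(y)|$, and let $X_0$ be its subspace of total mass zero. Write $\bar\delta_y=(\delta_y+\delta_{-y})/2$. By (4), for $\nu\in\mathcal C_R$ and $1\le p\le2$,
$$\|\nu\|_X\le C,\qquad\|\bar\delta_y-\nu\|_X\le Cw(y),\qquad\|w\|_{L^p(\nu)}\le Ca^{-1/p'}.\tag{5}$$
We have $\kappa(\theta)=\tau\|\theta\|^2$ if $L\|\theta\|\le1$, and $\kappa(\theta)=1$ otherwise. Hence $1-\cos2\pi y\theta\le Cw(y)\kappa(\theta)$, and
$$|\hat\sigma|\le C\|\sigma\|_X\,\kappa\qquad(\sigma\in X_0).\tag{6}$$
Let $\mathcal U_r=\{\nu+\sigma:\nu\in\mathcal C_R,\ \sigma\in X_0,\ \|\sigma\|_X\le r\}$.

**Lemma 8.** *There is $r=r(p_0)\in(0,1)$ such that every $\lambda\in\mathcal U_{3r}$ satisfies $|\hat\lambda|\le1-c\kappa$ and acts as a contraction on $\ell^p(\mathbb Z)$ for $p_0\le p\le p_0'$.*

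*Proof.* The Fourier bound holds for small $r$ by (4) and (6). Write $\lambda=\nu+\sigma$ and $\sigma(y)=(u_y+iv_y)^2$ with $u_y,v_y$ real. Put $\vartheta=2/p_0'$. On the strip $0\le\operatorname{Re}\zeta\le1$ define
$$\lambda_\zeta=\nu+\sum_y\Big(u_y+iv_y\frac{\tan(\pi\zeta/4)}{\tan(\pi\vartheta/4)}\Big)^2(\bar\delta_y-\nu).$$
This family is analytic, and $\lambda_\vartheta=\lambda$. Since $|\tan(\pi\zeta/4)|\le1$, the coefficients have modulus at most $C|\sigma(y)|$. So $\|\lambda_\zeta-\nu\|_X\le Cr$.

For small $r$, (4) and (6) show that every $\lambda_\zeta$ is an $\ell^2$ contraction. When $\operatorname{Re}\zeta=0$, the coefficients are nonnegative with sum at most one. Then $\lambda_\zeta$ is a probability measure, hence an $\ell^1$ contraction. Stein's interpolation theorem gives the claim for $p_0$. Duality and interpolation give the other exponents. ∎

Let $P(\lambda)$ be convolution with $\lambda^{\otimes d}$. A subscript $\xi$ will denote the Fourier symbol of an operator, so $P_\xi(\lambda)=\prod_j\hat\lambda(\xi_j)$. Applying Lemma 8 and (6) in each coordinate, we get, on $\mathcal U_{3r}$,
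$$\|P\|_{p\to p}\le1\quad(p_0\le p\le p_0'),\qquad|P_\xi|\le e^{-c\mathcal E(\xi)},\qquad|P_\xi-1|\le C\tau\psi(\xi).\tag{7}$$

### Polynomials and their kernels

Consider Banach-space-valued functions $Q$ of a measure $\lambda\in X$ of total mass one. We call $Q$ a *polynomial of degree at most $n$* if $Q(\lambda)=\int Q^{[n]}d\lambda^{\otimes n}$, where the kernel $Q^{[n]}$ is bounded on $\mathbb Z^n$ and invariant under signed permutations.

The kernel is unique by polarization. For $N\ge n$, the kernel $Q^{[N]}(y)$ is the average of $Q^{[n]}(y_I)$ over the $n$-element sets $I$. So for a finite permutation-invariant signed measure $\mu$ on $\mathbb Z^d$, the value
$$Q\langle\mu\rangle=\int Q^{[N]}\,d\mu^{(N)}\qquad(n\le N\le d)$$
does not depend on $N$.

The kernel $P^{[d]}(y)$ is the average of the translations by the signed permutations of $y$. Thus $P\langle\mu\rangle f=\mu*f$ for $\mu\in\mathcal M_R$.

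Let $D_kQ(\nu)$ be $1/k!$ times the $k$-th derivative of $Q$ at $\nu$, a symmetric $k$-linear form on $X_0$. If $\|\sigma_i\|_X\le b_i$, Cauchy's formula and $k^k/k!\le e^k$ give
$$\|D_kQ(\nu)[\sigma_1,\dots,\sigma_k]\|\le\Big(\frac er\Big)^k\prod_ib_i\sup_{|z_i|\le r/(kb_i)}\Big\|Q\Big(\nu+\sum_iz_i\sigma_i\Big)\Big\|.\tag{8}$$

Fix $\nu\in\mathcal C_R$. Integrating $Q^{[N]}$ against $\bigotimes_i(\nu+(\bar\delta_{y_i}-\nu))$ and expanding gives the Hoeffding decomposition $Q^{[N]}=\sum_{k=0}^N F_k$, where
$$F_k(y)=\binom Nk^{-1}\sum_{|I|=k}\Phi_k(y_I),\qquad\Phi_k(y_1,\dots,y_k)=D_kQ(\nu)[\bar\delta_{y_1}-\nu,\dots,\bar\delta_{y_k}-\nu].$$
Each $\Phi_k$ has $\nu$-mean zero in every variable. We call $F_k$ the *level $k$* component. It vanishes if $k$ exceeds the degree of $Q$.

**Lemma 9.** *There is $\delta=\delta(p_0)\in(0,1)$ with the following property. Let $p_0\le p\le2$, and let $Q$ be a scalar or $\ell^p$-valued polynomial of degree at most $N$. For $\nu\in\mathcal C_R$ and $0\le k\le\delta aN$,*
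$$\|F_k\|_{L^p(\nu^{\otimes N};\ell^p)}\le2^{-k}\sup_{\mathcal U_r}\|Q\|.$$

*Proof.* The case $k=0$ is trivial. Normalize the supremum to be one. By (8) and (5), $\|\Phi_k\|_{L^p(\nu^{\otimes k};\ell^p)}\le(Ca^{-1/p'})^k$.

Consider the linear map that centres a function of $k$ variables in each variable and then averages over the $k$-element sets $I$. Its $L^1$ norm is at most $2^k$. Its $L^2$ norm is at most $\binom Nk^{-1/2}$, by orthogonality. By the Riesz–Thorin and Fubini theorems,
$$\|F_k\|_{L^p(\nu^{\otimes N};\ell^p)}\le2^k\binom Nk^{-1/p'}(Ca^{-1/p'})^k\le\Big(2C\Big(\frac k{aN}\Big)^{1/p'}\Big)^k .$$
Choose $\delta$ small. ∎

### The expansion

Put $\omega=\gamma_R$, and define polynomials $\Pi_k$ of degree at most $k$ by
$$P(\omega+z(\lambda-\omega))=\sum_{k=0}^dz^k\Pi_k(\lambda).$$
Their kernels are $\Pi_k^{[k]}(y)=D_kP(\omega)[\bar\delta_{y_1}-\omega,\dots,\bar\delta_{y_k}-\omega]$.

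Let $U=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\eta\}$, where $\eta=\eta(p_0)<1$ satisfies $\eta\|\nu-\omega\|_X\le r$ for all $\nu\in\mathcal C_R$. Since $\mathcal C_R$ is convex,
$$\omega+z(\lambda-\omega)\in\mathcal U_{3r}\qquad(z\in U,\ \lambda\in\mathcal U_r).$$
Take a conformal map $\varphi$ from the unit disc onto $U$ with $\varphi(0)=0$ and $\varphi(\varrho)=1$ for some $\varrho\in(0,1)$. Define $P_n(\lambda)$ to be $\varrho^n$ times the $n$-th Taylor coefficient of $\zeta\mapsto P(\omega+\varphi(\zeta)(\lambda-\omega))$. As $\varphi(0)=0$ and $|\varphi|\le2$,
$$P_n=\sum_{k\le\min(n,d)}c_{n,k}\Pi_k,\qquad|c_{n,k}|\le2^k.\tag{9}$$
So $P_n$ has degree at most $n$. On $\mathcal U_r$ we have $P=\sum_{n\ge0}P_n$, and (7) with Cauchy's estimate gives
$$\|P_n\|_{p\to p}\le\varrho^n,\qquad|P_{n,\xi}|\le\varrho^ne^{-c\mathcal E(\xi)},\qquad|P_{n,\xi}-\mathbf 1_{n=0}|\le C\varrho^n\tau\psi(\xi).\tag{10}$$

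Put $n_0=\lfloor\delta ad\rfloor<d$. If $Q$ is an $\ell^p(\mathbb Z^d)$-valued polynomial of degree at most $n\le n_0$, and $p_0\le p\le2$, then
$$\Big\|\max_{\mu\in\mathcal M_R}|Q\langle\mu\rangle|\Big\|_p\le C\varrho^{-n/2}\sup_{\mathcal U_r}\|Q\|_p .\tag{11}$$
To see this, take $N=\max(1,\lceil n/(\delta a)\rceil)\le d$. Then $n\le\delta aN\le n+1$. Apply Proposition 7 to $Q^{[N]}$ with $\varepsilon=\frac\delta2\log\frac1\varrho$, and bound each of its levels by Lemma 9.

Let $T=\sum_{n\le n_0}P_n$, and define
$$E(y)=P^{[d]}(y)-T^{[d]}(y)-\chi(y)\,JT^{[d]}(y)J .$$
Then
$$\mu_S*f=T\langle\mu_S\rangle f+JT\langle\chi\mu_S\rangle Jf+\int E(y)f\,d\mu_S(y).\tag{12}$$
Let $\Gamma$ be the set of $\xi\in\mathbb T^d$ such that $\|\xi_j\|\le1/4$ for at least $d/2$ indices $j$. Note that $\mathbb T^d=\Gamma\cup(\Gamma+\mathbf h)$.

**Lemma 10.** *For $\nu\in\mathcal C_R$, with norms in $L^2(\nu^{\otimes d})$,*
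$$\|P^{[d]}_\xi-T^{[d]}_\xi\|\le Ce^{-cad}\quad(\xi\in\Gamma),\qquad\|E_\xi\|\le Ce^{-cad}\quad(\xi\in\mathbb T^d).$$

*Proof.* Let $\xi\in\Gamma$. On $\mathcal U_r$ we have $|P_\xi-T_\xi|\le C\varrho^{n_0}$. By Lemma 9, the levels $k\le n_0$ contribute at most $C\varrho^{n_0}$. The higher levels are those of $P_\xi^{[d]}$. For the first bound it therefore suffices to show that the level $k$ component $F_k$ of $P^{[d]}_\xi$ has norm at most $e^{-ck}$.

The kernel $P_\xi^{[d]}$ is the symmetrization of $\prod_j\cos2\pi\xi_jy_j$. Write $\cos2\pi\xi_jy=m_j+\phi_j(y)$, where $m_j=\hat\nu(\xi_j)$, and put $v_j=\|\phi_j\|_{L^2(\nu)}$. Then
$$1-m_j^2-v_j^2=\tfrac12(1-\hat\nu(2\xi_j)),\qquad v_j^2\le2(1-m_j)\le C\kappa(\xi_j).$$
If $\|\xi_j\|\le1/4$, the first quantity is at least $c\kappa(\xi_j)$ by (4). Hence $m_j^2+t_jv_j^2\le1$ for all $j$, where $t_j=1+c$ if $\|\xi_j\|\le1/4$ and $t_j=1$ otherwise.

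For $|I|=k$, the symmetrization of $\prod_{j\in I}\phi_j(y_j)$ is an average of $\binom dk$ orthogonal functions, each of norm at most $\prod_{j\in I}v_j$. The triangle, Cauchy–Schwarz and Maclaurin inequalities now give
$$\|F_k\|^2\le\binom dk^{-1}\Big(\sum_{|I|=k}\prod_{j\in I}v_j\prod_{j\notin I}|m_j|\Big)^2\le\binom dk^{-1}\sum_{|I|=k}\prod_{j\in I}t_j^{-1}\le\Big(\frac1d\sum_jt_j^{-1}\Big)^k .$$
The last expression is at most $e^{-ck}$ because $\xi\in\Gamma$. This proves the first bound.

Since $P^{[d]}_{\xi+\mathbf h}=\chi P^{[d]}_\xi$, we have $E_{\xi+\mathbf h}=\chi E_\xi$. So we may assume $\xi\in\Gamma$ in the second bound too. Then $\mathcal E(\xi+\mathbf h)\ge ad/32$. By (10) and Lemma 9, $\|T^{[d]}_{\xi+\mathbf h}\|\le Ce^{-cad}$, which completes the proof. ∎

**Proposition 11.** *For $1<p\le2$, we have $\big\|\max_{S\in\mathcal S_R}|\mu_S*f|\big\|_p\le C_p\|f\|_p$.*

*Proof.* Choose $p_0<p$. By (10) and (11), the first two terms of (12) contribute at most $C\sum_n\varrho^{n/2}\|f\|_p$.

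For $\nu\in\mathcal C_R$, consider $f\mapsto E(\cdot)f$ as a map from $\ell^p$ to $L^p(\nu^{\otimes d};\ell^p)$. Its norm is at most $C$ at the exponent $p_0$, by Lemma 9 applied to $T$. It is at most $Ce^{-cad}$ at the exponent $2$, by Lemma 10 and Plancherel's theorem. Interpolate, and then apply Proposition 7 with $N=d$ and small $\varepsilon$. This gives
$$\Big\|\max_{S\in\mathcal S_R}\Big|\int E(y)f\,d\mu_S(y)\Big|\Big\|_p\le C_pe^{-c_pad}\|f\|_p ,\tag{13}$$
which bounds the last term of (12). ∎

## 5. Decay in frequency

In this section take $p_0=3/2$. Let $W$ be the simple random walk operator, with symbol $1-2\psi/d$. The semigroup $\tilde H_t=\exp(-\frac{td}4(\mathrm{Id}-W^2))$ satisfies (F1). Its symbol is $e^{-t\tilde\psi}$, where $\tilde\psi=\psi(1-\psi/d)$. We have
$$\tilde\psi(\xi)=\tilde\psi(\xi+\mathbf h)\le\min(\psi(\xi),\psi(\xi+\mathbf h)),\qquad\psi\le4\tilde\psi\ \text{ on }\Gamma .$$
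Put $\alpha_S=\mu_S(\{\chi=1\})$ and
$$\mathcal D_Rf=\max_{S\in\mathcal S_R}\big|\mu_S*f-(\alpha_S+(1-\alpha_S)W)\tilde H_\tau f\big|.$$

We will use the following dichotomy. If $M\ge1$ and $\tau\psi(\xi)\ge M^8$, then
$$\mathcal E(\xi)\ge M^4/\pi^2\qquad\text{or}\qquad L\|\xi_j\|>M^2\ \text{ for some }j.\tag{14}$$
Indeed, if the second alternative fails, then $\tau\sin^2\pi\xi_j\le\pi^2M^4\kappa(\xi_j)$ for all $j$.

**Proposition 12.** *Let $\Lambda\ge1$. If $\hat f$ is supported in $\{\tau\tilde\psi\le1/\Lambda\}$ or in $\{\tau\tilde\psi\ge\Lambda\}$, then $\|\mathcal D_Rf\|_2\le C\Lambda^{-c}\|f\|_2$.*

*Proof.* Normalize $\|f\|_2=1$.

*Low frequencies.* Split $f$ into parts with spectra in $\Gamma$ and in its complement, and conjugate the second part by $J$. This replaces $\mu_S$ by $\chi\mu_S$, which has total mass $2\alpha_S-1$, and replaces $W$ by $-W$.

Both parts now have spectrum in $\Gamma\cap\{\tau\psi\le4/\Lambda\}$. On this set the symbols of $\tilde H_\tau$ and $W\tilde H_\tau$ are $1+O(1/\Lambda)$, because $1/d<2R\le2\tau$. So it suffices to bound, for $g$ with spectrum in this set, the maximum over $\mu\in\mathcal M_R$ of
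$$\mu*g-\mu(\mathbb Z^d)g=(T-\mathrm{Id})\langle\mu\rangle g+\int(P^{[d]}-T^{[d]})(y)g\,d\mu(y).$$
The first term contributes $O(1/\Lambda)$, by (10) and (11).

For the second, take norms in $L^2(\nu^{\otimes d})$ with $\nu\in\mathcal C_R$. Since $P_\xi^{[d]}$ takes values in $[-1,1]$,
$$\|P_\xi^{[d]}-1\|^2\le2(1-P_\xi(\nu))\le C/\Lambda .$$
Also $\|T_\xi^{[d]}-1\|\le C/\Lambda$, by (10) and Lemma 9. Taking the geometric mean with Lemma 10 gives $\|P_\xi^{[d]}-T_\xi^{[d]}\|\le C\Lambda^{-1/4}e^{-cad}$. Plancherel's theorem and Proposition 7 finish this case.

*High frequencies.* The terms involving $\tilde H_\tau$ contribute $O(e^{-\Lambda})$. Put $M=\Lambda^{1/8}$. For $\xi$ in the spectrum of $f$, (14) holds at both $\xi$ and $\xi+\mathbf h$.

If $L\le M^2$, the first alternative holds at both points, and $ad\ge M^4/\pi^2$. By (10), (11) and (13), all terms of (12) then contribute $O(e^{-cM^4})$.

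Suppose that $L>M^2$, so that $a=1$ and $L=R$. We claim that
$$\begin{aligned}\big\|\max_S|\Pi_k\langle\mu_S\rangle f|\big\|_2&\le C^{k+1}M^{-1/2}&&(0\le k\le d),\\ \big\|\max_S|\Pi_k\langle\chi\mu_S\rangle Jf|\big\|_2&\le C^{k+1}M^{-1/2}&&(0\le k<d).\end{aligned}\tag{15}$$

Let $\beta$ be the uniform law on $[-h,h]\cap\mathbb Z$, where $h=\lceil L/M\rceil\le L$. By Proposition 6, both $\mu_S^{(k)}$ and $\mu_S^{(k)}*\beta^{\otimes k}$ are at most $C^{k+1}\Omega^{\otimes k}$. By (8), $\|\Pi_k^{[k]}(y)\|_{2\to2}\le C^k\prod_i w(y_i)$. Moreover, $\sum_y w(y)^2\Omega(y)\le C$. So for any signed measures $\pi_S$ on $\mathbb Z^k$ with $|\pi_S|\le2C^{k+1}\Omega^{\otimes k}$, and any $g$, the Cauchy–Schwarz inequality gives
$$\Big\|\max_S\Big|\int\Pi_k^{[k]}(y)g\,d\pi_S(y)\Big|\Big\|_2\le C^{k+1}\max_S\|\pi_S\|_1^{1/2}\,\|g\|_2 .\tag{16}$$

A line parallel to a coordinate axis meets $S$ in a symmetric interval or not at all. Also $\mu_S^{(1)}(0)\le5/L$ by Lemma 5(a). This has two consequences.

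First, $\chi$ sums to $\pm1$ on each such interval, so $\|(\chi\mu_S)^{(k)}\|_1\le5/L$ for $k<d$. With (16), this proves the second line of (15).

Second, a unit shift changes $\mu_S$ by at most $10/L$ in $\ell^1$. Hence
$$\|\mu_S^{(k)}-\mu_S^{(k)}*\beta^{\otimes k}\|_1\le20k/M .$$
By (16), in the first line of (15) we may replace $\Pi_k\langle\mu_S\rangle$ by
$$\int\Pi_k^{[k]}\,d(\mu_S^{(k)}*\beta^{\otimes k})=\int D_kP(\omega)[\sigma_{y_1},\dots,\sigma_{y_k}]\,d\mu_S^{(k)}(y),\qquad\sigma_y=\bar\delta_y*\beta-\omega .$$

Apply (8) to $P_\xi$ with $b_i=Cw(y_i)\ge1$. The measures $\lambda=\omega+\sum_i z_i\sigma_{y_i}$ occurring there lie in $\mathcal U_r$, and $\sum_i|z_i|\le1$. Under the first alternative in (14), (7) gives $|P_\xi(\lambda)|\le C/M$. Under the second, Lemma 4 gives $|\hat\omega(\xi_j)|,|\hat\beta(\xi_j)|\le1/M$, so $|P_\xi(\lambda)|\le|\hat\lambda(\xi_j)|\le3/M$. Therefore
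$$\|D_kP(\omega)[\sigma_{y_1},\dots,\sigma_{y_k}]f\|_2\le C^{k+1}M^{-1}\prod_iw(y_i).$$
Summing against $C^{k+1}\Omega^{\otimes k}$ completes the proof of (15).

By (9), (10), (11) and (15), for $n\le n_0$ the maximal functions of $P_n\langle\mu_S\rangle f$ and $P_n\langle\chi\mu_S\rangle Jf$ have $\ell^2$ norm at most
$$\min(C\varrho^{n/2},\,C^{n+1}M^{-1/2})\le C\varrho^{n/4}M^{-c}.$$
These bounds are summable in $n$. The last term of (12) contributes at most $Ce^{-cd}$, by (13). It also contributes at most $C^{d+1}M^{-1/2}$, by (12), (15) and $P=\sum_{k\le d}\Pi_k$. The minimum of these two bounds is at most $CM^{-c}$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** By interpolation with $\ell^\infty$, we may assume $1<p<2$. Restrict $R$ to a finite set of scales. Let $\mathfrak b<\infty$ be the $\ell^p$ operator norm of $f\mapsto\max_R\max_{S\in\mathcal S_R}|\mu_S*f|$. It suffices to bound $\mathfrak b$ in terms of $p$ alone.

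Put $\Delta_{R,i}=\tilde H_{2^{i-1}\tau}-\tilde H_{2^i\tau}$. The numbers $\tau=\tau(R)$ are distinct powers of two. For finitely supported $f$, we have $f=\sum_{i\in\mathbb Z}\Delta_{R,i}f$ in $\ell^2$. Hence
$$\max_R\max_{S\in\mathcal S_R}|\mu_S*f|\le(\mathrm{Id}+W)\sup_t|\tilde H_tf|+\sum_i\mathcal G_if,\qquad\mathcal G_if=\Big(\sum_R|\mathcal D_R\Delta_{R,i}f|^2\Big)^{1/2}.\tag{17}$$

Let $f_{R,n}$ be the Fourier projection of $f$ onto $\{2^n\le\tau\tilde\psi<2^{n+1}\}$. On that set the symbol of $\Delta_{R,i}$ is $O(2^{-|i+n|})$. For fixed $n$, the sets are disjoint as $R$ varies. Proposition 12 therefore gives
$$\|\mathcal G_if\|_2\le C\sum_n2^{-c|n|-|i+n|}\Big(\sum_R\|f_{R,n}\|_2^2\Big)^{1/2}\le C2^{-c'|i|}\|f\|_2 .\tag{18}$$

Fix $p_1\in(1,p)$, and consider the map $(g_R)\mapsto(\mathcal D_Rg_R)$. It has norm at most $C$ on $\ell^{p_1}(\ell^{p_1})$, by Proposition 11. It has norm at most $\mathfrak b+C$ on $\ell^p(\ell^\infty)$, by (F1) and the positivity of the averages.

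Each $\mathcal D_R$ is the pointwise norm of a linear operator with values in a finite-dimensional $\ell^\infty$ space, so complex interpolation applies. With parameter $1-p_1/2<1/2$, it gives norm at most $C(1+\mathfrak b)^{1/2}$ on $\ell^{p_2}(\ell^2)$, for some $p_2\in(p_1,p)$. By (F1),
$$\|\mathcal G_if\|_{p_2}\le C(1+\mathfrak b)^{1/2}\|f\|_{p_2}.$$
Interpolating with (18), we obtain
$$\|\mathcal G_if\|_p\le C_p(1+\mathfrak b)^{1/2}2^{-c_p|i|}\|f\|_p .$$
Now (17) gives $\mathfrak b\le C_p(1+\mathfrak b)^{1/2}$, so $\mathfrak b$ is bounded in terms of $p$. Monotone convergence removes the restriction on the scales. ∎

**Proof of Corollary 2.** Let $p<\infty$. Take finitely many bodies $K_i$ and $0\le f\in C_c(\mathbb R^d)$. Apply Theorem 1 to the function $f(\cdot/n)$ and the bodies $nK_i$. As $n\to\infty$, the Riemann sums converge uniformly, which gives the inequality for this finite family. It extends to $f\in L^p$ by density.

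Each average depends continuously on $K$ in the Hausdorff metric. The supremum may therefore be taken over a countable family, and monotone convergence concludes the proof. ∎

## 7. Proof of Theorem 3

By monotone convergence we may let $t$ range over a finite set. Put $V_t=-\log(\nu_t/\nu_t(0))$. The functions $\min_z(V_t(z)+n|y-z|)$ are finite, even and convex in $y$, vanish at $0$, and are nonincreasing in $t$. They increase to $V_t$ as $n\to\infty$. By Fatou's lemma, we may thus assume that each $V_t$ is finite.

The width $s_t$ of $\nu_t$ is nondecreasing. Let $R(t)$ be the power of two with $R(t)\le s_t<2R(t)$, and let $\tau_t=\tau(R(t))$. Let $H_t$ be the heat semigroup, with symbol $e^{-t\psi}$. By (F2) and continuity in time, the family $H_{\tau_t}f$ satisfies the required inequalities. The three quantities in Theorem 3 obey quasi-triangle inequalities and are dominated by the 2-variation. So it suffices to prove
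$$\|V^2(G_tf-H_{\tau_t}f)\|_p\le C_p\|f\|_p .\tag{19}$$

Fix $R$, and interpolate the $V_t$ linearly between consecutive times with $R(t)=R$. This gives a continuous path of log-concave laws with widths in $[R,2R)$. Along it, $\nu(y)$ is the product of the nondecreasing function $e^{-V(y)}$ and the nonincreasing function $(1+s)^{-1}$. So the total variation of $\nu(y)$ is at most four times its maximum.

By (4), the path has length at most $C$ in $X$. Parametrize it as a $C$-Lipschitz map $\lambda_R:[0,1]\to\mathcal L_R$. Then (7) and Cauchy's estimate give, for every $1<p<\infty$,
$$\|P(\lambda_R(x))-P(\lambda_R(x'))\|_{p\to p}\le C_p|x-x'|.\tag{20}$$
From (7), (14) and Lemma 4 we also get
$$|P_\xi(\lambda_R(x))-e^{-\tau\psi(\xi)}|\le C\min\big(\tau\psi(\xi),(\tau\psi(\xi))^{-1/4}\big).\tag{21}$$

For $l\ge0$ and $0\le m<2^l$, put
$$U^l_{R,m}=P(\lambda_R((m+1)2^{-l}))-P(\lambda_R(m2^{-l})).$$
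For $l=-1$, use the single operator $U^{-1}_{R,0}=P(\lambda_R(0))-H_\tau$. By (F3),
$$V^2(G_tf-H_{\tau_t}f)\le C\sum_{l\ge-1}\Big(\sum_{R,m}|U^l_{R,m}f|^2\Big)^{1/2}.\tag{22}$$

Fix $l$, and consider the diagonal operator $(g_{R,m})\mapsto(U^l_{R,m}g_{R,m})$. Its norm is at most $C_p2^{-l}$ on $\ell^p(\ell^p)$, by (20). It is at most $C_p$ on $\ell^p(\ell^\infty)$, by Theorem 1 and (F1), and hence also on $\ell^p(\ell^1)$, by duality. Interpolation bounds its norm on $\ell^p(\ell^2)$ by
$$C_p2^{-l\min(p,p')/2}\le C_p'2^{-l/2}.$$

Now put $\Delta_{R,i}=H_{2^{i-1}\tau}-H_{2^i\tau}$ and $g_{R,m}=\Delta_{R,i}f$. There are at most $2^{l+1}$ values of $m$, so (F1) gives
$$\Big\|\Big(\sum_{R,m}|U^l_{R,m}\Delta_{R,i}f|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p\qquad(1<p<\infty).$$
For $p=2$, Plancherel's theorem with (20) and (21) improves the constant to
$$C2^{l/2}\min(2^{-l},2^{-c|i|})\le C2^{-l/4-c|i|/4}.$$
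By interpolation, the constant is at most $C_p2^{-c_p(l+|i|)}$ for every $1<p<\infty$. Since $f=\sum_i\Delta_{R,i}f$ for finitely supported $f$, summing over $i$ and $l$ in (22) proves (19) for such $f$. The general case follows by density. ∎
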